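\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,mathtools,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\ii}{\mathrm{i}}
\allowdisplaybreaks

\begin{document}
\title[Splitting Schemes with Polynomially Many Stages]{Splitting and Composition Schemes of Arbitrary Order with Polynomially Many Stages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct splitting and composition schemes of arbitrary order $p$ with $\calO(p^6)$ stages, whereas the classical constructions of Suzuki and Yoshida need exponentially many. The coefficients are real and given in closed form. The schemes combine damped inner iterations of prescribed length with an extrapolation that uses products instead of sums. A variant approximates unitary dynamics over a fixed time up to an error $\varepsilon$ with $\calO\big((\log\frac1\varepsilon\,\log\log\frac1\varepsilon)^2\big)$ stages. Hence, plain product formulas reach high precision at polylogarithmic cost.
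\end{abstract}

\maketitle

%=============================================================================
\section{Introduction}

Splitting schemes approximate the flow of a differential equation by a product of flows of simpler equations. They are a standard tool in geometric integration~\cite{HaiLW06,BlaCM24} and, under the name \textit{product formulas}, in quantum simulation~\cite{Llo96,ChiSTWZ21}. Their main advantage is that a product inherits every group property of its factors, such as being symplectic, volume preserving, or unitary.

Higher order is usually obtained by composing a symmetric second-order scheme with itself, using different step sizes. The \textit{triple jump}~\cite{CreG89,Suz90,Yos90} reaches any even order $p$ with $3^{p/2-1}$ stages, and the \textit{fractal scheme} of Suzuki~\cite{Suz90} needs $5^{p/2-1}$. For small $p$, shorter schemes have been found by solving the order conditions numerically~\cite{Yos90,SofS05}. The number of these conditions, however, also grows exponentially in $p$. To the best of our knowledge, it has remained open whether the number of stages has to grow exponentially.

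The same question limits the precision of product formulas. Optimizing the order of Suzuki's scheme gives an error $\varepsilon$ with $\exp\big(\calO(\sqrt{\log(1/\varepsilon)})\big)$ stages~\cite{BerACS07}. The commutator bounds of~\cite{ChiSTWZ21} improve the dependence on the problem, but not the dependence on $\varepsilon$. Polylogarithmic cost is known for algorithms which leave the class of product formulas. These use auxiliary qubits and controlled operations~\cite{BerCCKS14,LowC17}, linear combinations of products~\cite{LowKW19}, or, as far as the circuit depth is concerned, an extrapolation of measured expectation values~\cite{WatW24}.

Our construction resembles a decoupling scheme for poroelasticity by Altmann and Deiml~\cite{AltD24}, which combines an extrapolation with a damped inner iteration. Their key idea is that the inner iteration need not be run until it converges. Its error obeys a linear recursion whose spectrum is located in advance, so that the damping and the number of inner steps can be fixed a priori. Both are also fixed a priori in our composition schemes. The extrapolation, however, has to be written as a product. For this, we use an identity that underlies the dynamical decoupling sequence of Uhrig~\cite{Uhr07,YanL08,PasU10}.

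In this paper, we show that polynomially many stages suffice. The schemes are introduced in Section~\ref{sec:methods} and analyzed in Section~\ref{sec:convergence}. Theorem~\ref{thm:order} gives order $p$ with fewer than $p^6/3$ stages for every multiple $p$ of four, for linear as well as nonlinear problems. Theorem~\ref{thm:precision} gives an error $\varepsilon$ for unitary problems with a number of stages that is almost quadratic in $\log(1/\varepsilon)$. The examples of Section~\ref{sec:examples} show that both bounds are optimal up to the value of the exponent, which we do not determine.

%=============================================================================
\section{Preliminaries}\label{sec:prelim}

This section fixes the algebraic setting and provides the extrapolation identity. The model problem is the linear system
\begin{equation}\label{eq:linear}
	\dot y = Hy, \qquad H = H_1+\dots+H_m,
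\end{equation}
with square matrices $H_i$ whose exponentials are available. For a step size $\tau$, the \textit{Strang splitting} reads
\begin{equation}\label{eq:strang}
	S(\tau) = e^{\tau H_1/2}\cdots e^{\tau H_{m-1}/2}\, e^{\tau H_m}\, e^{\tau H_{m-1}/2}\cdots e^{\tau H_1/2}.
\end{equation}
For the order of a composition, only the following structure matters.

\begin{assumption}[Basic scheme]\label{ass:basic}
Let $\calA$ be an associative complex algebra with unit $I$. The basic scheme is a formal power series $S(\tau)=I+\sum_{k\ge1}\tau^kS_k$ with $S_k\in\calA$ and $S(\tau)S(-\tau)=I$. We write $H\coloneqq S_1$.
\end{assumption}

\begin{definition}\label{def:order}
Real numbers $a_1,\dots,a_s$ form a \textit{composition scheme of order $p$ with $s$ stages} if
\[
	S(a_s\tau)\cdots S(a_1\tau) = e^{\tau H}+\calO(\tau^{p+1})
\]
for every $S$ satisfying Assumption~\ref{ass:basic}. The scheme is \textit{symmetric} if $a_{s+1-i}=a_i$ for all $i$. The smallest possible number of stages is denoted by $s(p)$.
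\end{definition}

Here, $\calO(\tau^{p+1})$ means that the coefficients of $\tau^0,\dots,\tau^p$ agree. Nonlinear problems $\dot y=f(y)$ are covered in the usual way, cf.~\cite[Ch.~III]{HaiLW06}. Let $\Psi_\tau$ be a smooth and consistent one-step method with $\Psi_\tau\circ\Psi_{-\tau}=\operatorname{id}$. The Taylor expansion of $g\circ\Psi_\tau$ has the form $S(\tau)g$ with differential operators $S_k$ and $H=f\cdot\nabla$, and the exact flow corresponds to $e^{\tau H}$. We take for $\calA$ the linear operators on smooth functions, multiplied in reversed order, and for $g$ the coordinate functions. Definition~\ref{def:order} then states that $\Psi_{a_s\tau}\circ\dots\circ\Psi_{a_1\tau}$ has classical order $p$.

In the following, trigonometric polynomials are $2\pi$-periodic and may have coefficients in~$\calA$.

\begin{lemma}[Extrapolation by products]\label{lem:extrapolation}
Let $p,\delta,N$ be positive integers with $N>p\,\delta$. Consider $T(\eta)=I+\sum_{k=1}^p\tau^kT_k(\eta)$, where $T_k$ is an even trigonometric polynomial of degree at most $k\delta$. Then, with $\eta_j\coloneqq j\pi/N$,
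\begin{equation}\label{eq:extrapolation}
	T(0) = T(\eta_1)\,T(\eta_2)^{-1}\,T(\eta_3)\cdots T(\eta_{2N-2})^{-1}\,T(\eta_{2N-1}) + \calO(\tau^{p+1}).
\end{equation}
\end{lemma}

\begin{proof}
We compute modulo $\tau^{p+1}$. The series $I+\sum_k\tau^kX_k(\theta)$ with trigonometric polynomials $X_k$ of degree at most $k\delta$ form a group. Hence,
\[
	M(\theta)\coloneqq T(\theta+\eta_0)^{-1}\,T(\theta+\eta_1)\,T(\theta+\eta_2)^{-1}\cdots T(\theta+\eta_{2N-1})
	= I+\sum_{k=1}^p\tau^kM_k(\theta),
\]
where each $M_k$ has degree less than $N$.

A shift of $\theta$ by $2\pi/N$ moves the first two factors to the end of the product. Denoting their product by $B(\theta)=I+\calO(\tau)$, we have
\begin{equation}\label{eq:conjugation}
	M(\theta+2\pi/N) = B(\theta)^{-1}M(\theta)\,B(\theta).
\end{equation}
For $\theta=\pi/(2N)$, the arguments of the factors with indices $j$ and $2N-1-j$ add up to $2\pi$, and their exponents are opposite. Since $T$ is even, the product cancels from the middle outwards, i.e., $M(\pi/(2N))=I$.

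Now assume that $M_1,\dots,M_{k-1}$ vanish identically. Then~\eqref{eq:conjugation} shows that $M_k$ has period $2\pi/N$. As its degree is less than $N$, it is constant, and the value at $\pi/(2N)$ shows $M_k=0$. By induction, $M=I$. The choice $\theta=0$ gives~\eqref{eq:extrapolation}.
\end{proof}

\begin{remark}
For $T(\eta)=e^{\tau\mu X}e^{-\tau\mu Y}$ with $\mu=\sin^2(\eta/2)$, Lemma~\ref{lem:extrapolation} is the universality of Uhrig's pulse sequence~\cite{Uhr07}, proved in~\cite{YanL08}. The general case is in essence the time-dependent version of this result~\cite{PasU10}. We therefore do not claim the identity as new. In these works, $\mu$ is the physical time. Here, it will be a discretization parameter.
\end{remark}

%=============================================================================
\section{Composition Schemes of Higher Order}\label{sec:methods}

We first recall two classical ways of raising the order and then derive the new schemes.

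\subsection{Recursive compositions}
If $S$ is symmetric and of even order $q$, then
\[
	S(a\tau)\,S((1-2a)\tau)\,S(a\tau), \qquad a = \big(2-2^{1/(q+1)}\big)^{-1},
\]
is symmetric and of order $q+2$; see~\cite[Sect.~II.4]{HaiLW06}. This yields $s(p)\le3^{p/2-1}$ for even $p$. The growth is exponential because each level of the recursion removes only the leading error term.

\subsection{Linear extrapolation}
An inner iteration with $K$ equal substeps gives
\begin{equation}\label{eq:trotter}
	S(\tau/K)^K = \exp\big(\tau H+h^2\tau^3Y_3+h^4\tau^5Y_5+\dots\big), \qquad h=1/K,
\end{equation}
with certain $Y_3,Y_5,\ldots\in\calA$. This converges only slowly as $K\to\infty$. Polynomial extrapolation in $h^2$, however, removes many error terms at once, and it is well conditioned if the nodes are close to Chebyshev points~\cite{LowKW19}. The result is a sum of products. As such, it is in general neither unitary nor symplectic.

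\subsection{A first multiplicative approach}\label{sec:methods:first}
Lemma~\ref{lem:extrapolation} offers a replacement for the sum. For $N=2$, the nodes $1-\cos\eta_j$ are equidistant and the right-hand side of~\eqref{eq:extrapolation} equals $T(\eta_1)T(\eta_2)^{-1}T(\eta_1)$. This is the multiplicative form of the predictor $2y^{n+1}-y^n$ used in~\cite{AltD24}.

For general $N$, we may apply the lemma to the right-hand side of~\eqref{eq:trotter} with $h$ proportional to $\sin(\eta/2)$. This recovers $e^{\tau H}$ to high order. Unfortunately, the ratio of the first two nodes is $2\cos(\pi/(2N))$, which is irrational for $N\ge2$. The numbers of inner steps $1/h$ can therefore not all be integers, and we do not obtain a composition scheme.

\subsection{An inner iteration with damping}
We replace the equidistant substeps by the increments of $\frac12(1-\cos\theta)$ along the angles $\theta=0,\eta,2\eta,\dots$ With a damping factor $\gamma(\eta)$, we define
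\begin{equation}\label{eq:increment}
	a(\theta,\eta)\coloneqq\tfrac12\,\gamma(\eta)\,\big(\cos\theta-\cos(\theta+\eta)\big).
\end{equation}
The iteration stops after $K$ steps, where $K\eta$ is an odd multiple of $\pi$. It may run around the circle several times before this happens. If $N$ is a power of two, such a $K$ exists for each of the nodes $\eta_1,\dots,\eta_{2N-1}$. The remaining node $\eta_0=0$ corresponds to infinitely many inner steps, i.e., to the exact flow.

As we will see, the inner iteration is governed by the difference operator $X(\theta)\mapsto X(\theta+\eta)-X(\theta)$. Up to order $p$, we need to invert its eigenvalues $e^{\ii\ell\eta}-1$ for $1\le|\ell|\le p$. The damping has to compensate for their zeros, which suggests
\begin{equation}\label{eq:damping}
	\gamma(\eta)\coloneqq\prod_{\ell=2}^p\frac{\sin(\ell\eta/2)}{\ell\,\sin(\eta/2)}
	= e^{-\ii p(p-1)\eta/4}\prod_{\ell=2}^p\frac{1+e^{\ii\eta}+\dots+e^{\ii(\ell-1)\eta}}{\ell}.
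\end{equation}
If $p$ is a multiple of four, then $\gamma$ is a real and even trigonometric polynomial of degree $p(p-1)/4$ with $|\gamma|\le1$ and $\gamma(0)=1$.

\subsection{Novel scheme of order \texorpdfstring{$p$}{p}}
Let $p$ be a multiple of four, and let $N$ be the smallest power of two with
\begin{subequations}\label{eq:scheme}
\begin{equation}\label{eq:scheme:N}
	N>p\,\delta, \qquad \delta\coloneqq\tfrac14\,p(p-1)+1.
\end{equation}
For $1\le j\le2N-1$ and $\eta_j=j\pi/N$, the number of inner steps and the coefficients are
\begin{equation}\label{eq:scheme:coefficients}
	K_j\coloneqq\frac{N}{\gcd(j,N)}, \qquad
	a_{j,k}\coloneqq\tfrac12\,\gamma(\eta_j)\,\big(\cos((k-1)\eta_j)-\cos(k\eta_j)\big),
\end{equation}
where $1\le k\le K_j$. The $j$th inner iteration reads
\begin{equation}\label{eq:scheme:inner}
	P_j(\tau)\coloneqq S(a_{j,K_j}\tau)\cdots S(a_{j,2}\tau)\,S(a_{j,1}\tau),
\end{equation}
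and one step of the scheme is given by
\begin{equation}\label{eq:scheme:outer}
	P(\tau)\coloneqq P_1(\tau)\,P_2(-\tau)\,P_3(\tau)\cdots P_{2N-2}(-\tau)\,P_{2N-1}(\tau).
\end{equation}
\end{subequations}

\begin{remark}\label{rem:symmetry}
Since $j<2N$, the number $\gcd(j,N)$ is the largest power of two dividing $j$. Thus, $K_j\eta_j$ is an odd multiple of $\pi$. This implies $a_{j,K_j+1-k}=a_{j,k}$ and, hence, $P_j(-\tau)=P_j(\tau)^{-1}$. Moreover, the indices $j$ and $2N-j$ lead to the same coefficients, so that~\eqref{eq:scheme} is symmetric.
\end{remark}

\subsection{A variant for prescribed precision}
If we aim for a small error rather than an exact order, there is a cheaper way around the obstacle of Section~\ref{sec:methods:first}. We damp the substeps so strongly towards the end of the inner iteration that its precise stopping point becomes irrelevant. As in double exponential quadrature~\cite{TakM74}, we use the profile
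\[
	x(u)\coloneqq1-\exp(1-e^u),
\]
which increases from $x(0)=0$ to $x(\infty)=1$. For any integer $N\ge2$, set $\sigma\coloneqq1+\log(4N)$. A single substep and the inner iteration with $K=\lceil\sigma/h\rceil$ steps are
\begin{subequations}\label{eq:variant}
\begin{align}
	E(u,h)&\coloneqq S\big(\tau\,(x(u+h)-x(u))\big), \label{eq:variant:substep}\\
	Q(h)&\coloneqq E((K-1)h,h)\cdots E(h,h)\,E(0,h). \label{eq:variant:inner}
\end{align}
One step of the variant then reads
\begin{equation}\label{eq:variant:outer}
	\widetilde P(\tau)\coloneqq Q(h_1)\,Q(h_2)^{-1}\,Q(h_3)\cdots Q(h_{2N-1}), \qquad
	h_j\coloneqq\frac{1}{64N}\,\sin\frac{j\pi}{2N}.
\end{equation}
\end{subequations}
Because of $S(\tau)^{-1}=S(-\tau)$, this is again a composition with real coefficients.

%=============================================================================
\section{Convergence Analysis}\label{sec:convergence}

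We start with scheme~\eqref{eq:scheme}. Although its inner iterations have different lengths, they turn out to be values of a single trigonometric polynomial, whose value at zero is the exact flow.

\begin{proposition}\label{prop:inner}
Let Assumption~\ref{ass:basic} hold, let $p$ be a multiple of four, and let $\delta$, $N$ be as in~\eqref{eq:scheme:N}. Then there exists $T(\eta)=I+\sum_{k=1}^p\tau^kT_k(\eta)$ with even trigonometric polynomials $T_k$ of degree at most $k\delta$ such that
\begin{subequations}
\begin{align}
	T(0) &= e^{\tau H}+\calO(\tau^{p+1}), \label{eq:inner:zero}\\
	T(\eta_j) &= P_j(\tau)+\calO(\tau^{p+1}), \qquad 1\le j\le2N-1. \label{eq:inner:nodes}
\end{align}
\end{subequations}
\end{proposition}

\begin{proof}
We compute modulo $\tau^{p+1}$. A trigonometric polynomial in $(\theta,\eta)$ is said to be of \textit{type $k$} if its degree is at most $k$ in $\theta$ and at most $k\delta$ in $\eta$. Types add under multiplication. The increment~\eqref{eq:increment} is of type $1$ and can be written as
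\[
	a(\theta,\eta)=\tfrac14\,\gamma(\eta)\,(1-e^{\ii\eta})\,\big(e^{\ii\theta}-e^{-\ii\eta}e^{-\ii\theta}\big).
\]
Together with the second expression in~\eqref{eq:damping}, this shows that
\begin{equation}\label{eq:divisibility}
	\frac{a(\theta,\eta)}{e^{\ii\ell\eta}-1}\quad\text{is a trigonometric polynomial of type $1$ for } 1\le\ell\le p.
\end{equation}
Since $\gamma$ is even, we further have
\begin{equation}\label{eq:reflections}
	a(-\theta-\eta,\eta)=-a(\theta,\eta), \qquad a(\theta+\eta,-\eta)=-a(\theta,\eta).
\end{equation}

The main step is to construct $\Phi(\theta,\eta)=\sum_{k=0}^p\tau^k\Phi_k(\theta,\eta)$ with $\Phi_0=I$ and
\begin{equation}\label{eq:recursion}
	\Phi(\theta+\eta,\eta)=S\big(\tau a(\theta,\eta)\big)\,\Phi(\theta,\eta), \qquad \Phi(0,\eta)=I,
\end{equation}
such that $\Phi_k$ is of type $k$ and even in $\theta$. We proceed by induction and omit the second argument. Let $1\le k\le p$, and assume that $\widehat\Phi\coloneqq\sum_{n<k}\tau^n\Phi_n$ has these properties and satisfies~\eqref{eq:recursion} modulo $\tau^k$. The coefficient of $\tau^k$ in~\eqref{eq:recursion} requires
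\begin{equation}\label{eq:difference}
	\Phi_k(\theta+\eta)-\Phi_k(\theta)=R(\theta)\coloneqq\sum_{n=1}^k a(\theta)^n\,S_n\,\Phi_{k-n}(\theta).
\end{equation}
The right-hand side is of type $k$, and we write $R(\theta)=\sum_{|\ell|\le k}r_\ell(\eta)\,e^{\ii\ell\theta}$. By the induction hypothesis,
\[
	\widehat\Phi(\theta+\eta)^{-1}\,S\big(\tau a(\theta)\big)\,\widehat\Phi(\theta)=I+\tau^kR(\theta)+\calO(\tau^{k+1}).
\]
Replacing $\theta$ by $-\theta-\eta$ turns the left-hand side into its inverse. This follows from the evenness of $\widehat\Phi$, the first identity in~\eqref{eq:reflections}, and the symmetry of $S$. We conclude that $R(-\theta-\eta)=-R(\theta)$, which means
\[
	r_0=0, \qquad r_{-\ell}=-e^{-\ii\ell\eta}\,r_\ell.
\]
In particular, $r_{-\ell}/(e^{-\ii\ell\eta}-1)=r_\ell/(e^{\ii\ell\eta}-1)$. Equation~\eqref{eq:difference} is therefore solved by
\[
	\Phi_k(\theta,\eta)\coloneqq\sum_{\ell=1}^k\frac{2\,r_\ell(\eta)}{e^{\ii\ell\eta}-1}\,\big(\cos(\ell\theta)-1\big),
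\]
which is even in $\theta$ and vanishes for $\theta=0$. Each summand of $R$ contains a factor $a$. Hence, by~\eqref{eq:divisibility}, the quotient $R/(e^{\ii\ell\eta}-1)$ is a trigonometric polynomial of type $k$, and so is $\Phi_k$. By continuity, \eqref{eq:difference} also holds at the zeros of the denominators. This completes the induction.

Next, we show that $\Phi$ is even in $\eta$. Equation~\eqref{eq:recursion} at the point $(\theta+\eta,-\eta)$ and the second identity in~\eqref{eq:reflections} give
\[
	\Phi(\theta,-\eta)=S\big(\tau a(\theta,\eta)\big)^{-1}\,\Phi(\theta+\eta,-\eta).
\]
Thus, $\Phi(\cdot,-\eta)$ and $\Phi(\cdot,\eta)$ satisfy the same recursion with the same value at $\theta=0$. They consequently agree for $\theta=0,\eta,2\eta,\dots$ If $\eta/\pi$ is irrational, these points are dense modulo $2\pi$. By continuity, $\Phi(\theta,-\eta)=\Phi(\theta,\eta)$ holds for all $\theta$ and $\eta$.

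We now set $T(\eta)\coloneqq\Phi(\pi,\eta)$, whose coefficients are even and have the stated degrees. Applying~\eqref{eq:recursion} $K_j$ times yields $\Phi(K_j\eta_j,\eta_j)=P_j(\tau)$. Since $K_j\eta_j$ is an odd multiple of $\pi$, this proves~\eqref{eq:inner:nodes}.

Finally, we differentiate~\eqref{eq:recursion} with respect to $\eta$ at $\eta=0$. With $a(\theta,0)=0$ and $\partial_\eta a(\theta,0)=\frac12\sin\theta$, we obtain
\[
	\partial_\theta\Phi(\theta,0)=\tfrac12\,\tau\sin\theta\;H\,\Phi(\theta,0).
\]
Hence, $\Phi(\theta,0)=\exp\big(\frac12\tau(1-\cos\theta)H\big)$, and $\theta=\pi$ gives~\eqref{eq:inner:zero}.
\end{proof}

The first main result follows by extrapolation.

\begin{theorem}[Polynomial number of stages]\label{thm:order}
For every multiple $p$ of four, \eqref{eq:scheme} is a symmetric composition scheme of order $p$. Its coefficients lie in $[-1,1]$, and its number of stages equals
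\[
	s=\tfrac13\,(4N^2-1)<\tfrac13\,p^6.
\]
In particular, $s(p)<\frac13(p+3)^6$ holds for all $p\ge1$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:inner} and~\eqref{eq:scheme:N}, we can apply Lemma~\ref{lem:extrapolation} to $T$. This gives
\[
	e^{\tau H}=P_1(\tau)\,P_2(\tau)^{-1}P_3(\tau)\cdots P_{2N-1}(\tau)+\calO(\tau^{p+1}).
\]
According to Remark~\ref{rem:symmetry}, the product equals $P(\tau)$ and is symmetric. The bound on the coefficients follows from $|\gamma|\le1$.

It remains to count the stages. For $K\in\{1,2,4,\dots,N\}$, the indices with $K_j=K$ are the odd multiples of $N/K$ below $2N$. There are $K$ of them, so that
\[
	s=1+4+16+\dots+N^2=\tfrac13\,(4N^2-1).
\]
The minimality of $N$ and $p\ge4$ imply $N\le2p\delta=\frac12p\,(p^2-p+4)\le\frac12p^3$, which gives $s<\frac13p^6$. For general $p$, we round up to a multiple of four.
\end{proof}

\begin{remark}
The coefficients do not depend on the basic scheme. With the Strang splitting of a smooth vector field $f_1+\dots+f_m$, we obtain a splitting scheme of order $p$ with at most $2(m-1)s+1$ flows. The St\"ormer--Verlet method leads to explicit symplectic integrators of order $p$ for separable Hamiltonians with $\calO(p^6)$ force evaluations. For general Hamiltonians, $\calO(p^6)$ steps of the implicit midpoint rule suffice. Some of the substeps are negative, which is unavoidable for real coefficients and $p>2$; see~\cite{She89,Suz91}.
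\end{remark}

We now turn to the variant~\eqref{eq:variant} and to error bounds in the spectral norm $\|\cdot\|$.

\begin{assumption}[Unitary dynamics]\label{ass:unitary}
The matrices $H_i$ in~\eqref{eq:linear} are skew-Hermitian with $\sum_i\|H_i\|\le\Lambda$ for some $\Lambda>0$, and $S$ is the Strang splitting~\eqref{eq:strang}.
\end{assumption}

Under this assumption, $S$ is unitary for real arguments. The profile enters through $\beta(u)\coloneqq\max_{|z-u|\le1}|x'(z)|$, where $u$ is real and $z$ complex. For $|\operatorname{Im}z|\le1$ and $r=e^{\operatorname{Re}z}$, the inequality $\cos1>\frac12$ gives $|x'(z)|\le r\,e^{1-r/2}\le2$. In particular, $\beta(u)\le e^{u+2}\exp(-\frac12e^{u-1})$, and we have
\begin{equation}\label{eq:beta}
	\beta(u)\le2, \qquad \int_v^\infty\beta(u)\,\mathrm{d}u\le 2e^3\exp\big(-\tfrac12e^{v-1}\big).
\end{equation}
The following result is the approximate counterpart of Proposition~\ref{prop:inner}.

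\begin{proposition}\label{prop:variant}
Let Assumption~\ref{ass:unitary} hold with $0<\Lambda\tau\le10^{-3}$, and set $\rho\coloneqq1/(16N)$. Then there exists a holomorphic matrix function $Z$ on the disc $|\mu|<\rho^2$ with $Z(0)=e^{\tau H}$, $\|Z(\mu)^{\pm1}\|\le2$, and
\begin{equation}\label{eq:variant:estimate}
	\big\|Z(h^2)-Q(h)\big\|\le2\,(\sigma+2)\,4^{-N} \qquad\text{for } 0<h\le\rho/2.
\end{equation}
\end{proposition}

\begin{proof}
Let $G$ be the modified generator from Lemma~\ref{lem:modified} in the appendix. Its propagator is defined by
\begin{equation}\label{eq:propagator}
	\partial_vW_\mu(v,u)=G(v,\mu)\,W_\mu(v,u), \qquad W_\mu(u,u)=I.
\end{equation}
By~\eqref{eq:modified:bound}, \eqref{eq:beta}, and $32e^3\cdot10^{-3}<\log2$, we have for $v\ge0$ and $|\mu|\le\rho^2$
\[
	\int_v^\infty\|G(u,\mu)\|\,\mathrm{d}u\le(\log2)\,\exp\big(-\tfrac12e^{v-1}\big).
\]
Gr\"onwall's lemma yields $\|W_\mu(v,u)\|\le2$ for all $u,v\ge0$. Moreover, the limit $Z(\mu)\coloneqq\lim_{v\to\infty}W_\mu(v,0)$ exists, with
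\begin{equation}\label{eq:tail}
	\big\|Z(\mu)-W_\mu(v,0)\big\|\le2\exp\big(-\tfrac12e^{v-1}\big).
\end{equation}
As a uniform limit, $Z$ is holomorphic, and it inherits the bounds $\|Z^{\pm1}\|\le2$. From $G(u,0)=\tau x'(u)H$ we get $Z(0)=e^{\tau H}$.

Now let $0<h\le\rho/2$ and $K=\lceil\sigma/h\rceil$. We exchange the $K$ unitary factors of $Q(h)$ one at a time for the corresponding propagators. By~\eqref{eq:modified:local}, this gives
\[
	\big\|Q(h)-W_{h^2}(Kh,0)\big\|\le2Kh\,4^{-N}\le2\,(\sigma+1)\,4^{-N}.
\]
For $v=Kh\ge\sigma$, the right-hand side of~\eqref{eq:tail} is at most $2e^{-2N}\le2\cdot4^{-N}$. The sum of the two bounds is~\eqref{eq:variant:estimate}.
\end{proof}

\begin{theorem}[Polylogarithmic cost]\label{thm:precision}
Let $t>0$, $0<\varepsilon<1$, and $L\coloneqq2+\log((1+\Lambda t)/\varepsilon)$. Then there exist real numbers $a_1,\dots,a_s$, depending only on $\Lambda t$ and $\varepsilon$, with
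\[
	s\le C\,(1+\Lambda t)\,L^2(\log L)^2
\]
such that
\[
	\big\|S(a_st)\cdots S(a_1t)-e^{tH}\big\|\le\varepsilon
\]
for every problem satisfying Assumption~\ref{ass:unitary}. The constant $C$ is absolute. In particular, it depends neither on $m$ nor on the size of the matrices.
\end{theorem}

\begin{proof}
We first consider one step of~\eqref{eq:variant} with $\Lambda\tau\le10^{-3}$. With $Z$ from Proposition~\ref{prop:variant} and $\mu_j\coloneqq\sin^2(j\pi/(2N))$, define
\[
	F(z)\coloneqq\big[Z(z\mu_0)^{-1}Z(z\mu_1)\big]\,\big[Z(z\mu_2)^{-1}Z(z\mu_3)\big]\cdots\big[Z(z\mu_{2N-2})^{-1}Z(z\mu_{2N-1})\big].
\]
The brackets do not change if $Z$ is replaced by $Z(0)^{-1}Z$. In the Taylor series of $Z(0)^{-1}Z(z\sin^2(\eta/2))$, the coefficient of $z^k$ is an even trigonometric polynomial in $\eta$ of degree at most $k$. Lemma~\ref{lem:extrapolation} with $\delta=1$, $p=N-1$, and $z$ in place of $\tau$ thus shows
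\[
	F(z)=I+\calO(z^N).
\]

To quantify this, we bound $F$ for $|z|\le\rho^2/2$. On this disc, Cauchy's estimate gives $\|Z'\|\le4/\rho^2$. Therefore,
\[
	\big\|Z(z\mu_j)^{-1}Z(z\mu_{j+1})\big\|\le1+\frac{8\,|z|}{\rho^2}\,|\mu_{j+1}-\mu_j|\le\exp\big(4\,|\mu_{j+1}-\mu_j|\big).
\]
The sequence $\mu_0,\dots,\mu_{2N-1}$ has total variation at most $2$, so that $\|F(z)\|\le e^8$. The Schwarz lemma now yields
\[
	\big\|F(\rho^2/16)-I\big\|\le(1+e^8)\,8^{-N}.
\]
Since $h_j^2=\mu_j\rho^2/16$ and $Z(0)=e^{\tau H}$ is unitary, this means
\[
	\big\|Z(h_1^2)\,Z(h_2^2)^{-1}\cdots Z(h_{2N-1}^2)-e^{\tau H}\big\|\le(1+e^8)\,8^{-N}.
\]
By~\eqref{eq:variant:estimate} and $\|Z^{-1}\|\le2$, each factor $Z(h_j^2)^{\pm1}$ differs from the unitary matrix $Q(h_j)^{\pm1}$ by at most $\kappa\coloneqq4(\sigma+2)4^{-N}$. We conclude that
\begin{equation}\label{eq:onestep}
	\big\|\widetilde P(\tau)-e^{\tau H}\big\|\le(1+e^8)\,8^{-N}+(1+\kappa)^{2N}-1\le C_1\,2^{-N}
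\end{equation}
with an absolute constant $C_1\ge4$. Using $h_{2N-j}=h_j$ and $\sin(j\pi/(2N))\ge j/N$ for $j\le N$, the number of stages of $\widetilde P(\tau)$ is
\begin{equation}\label{eq:count}
	\sum_{j=1}^{2N-1}\Big\lceil\frac{\sigma}{h_j}\Big\rceil\le2N+128\,\sigma N^2(1+\log N)=\calO\big(N^2(\log N)^2\big).
\end{equation}

Finally, we take $n\coloneqq\lceil10^3\Lambda t\rceil$ steps of size $\tau=t/n$ and set $N\coloneqq\lceil\log_2(C_1n/\varepsilon)\rceil$, so that $2\le N=\calO(L)$. Since all factors are unitary, \eqref{eq:onestep} implies $\|\widetilde P(\tau)^n-e^{tH}\|\le n\,C_12^{-N}\le\varepsilon$. The bound on $s$ follows from~\eqref{eq:count}.
\end{proof}

\begin{remark}
The product in Theorem~\ref{thm:precision} consists of at most $2ms$ factors of the form $e^{bH_i}$ with $b\in\R$. As a quantum algorithm, it is deterministic and needs no auxiliary qubits, controlled evolutions, or measurements. Algorithms with such resources remain asymptotically cheaper, cf.~\cite{LowC17}.
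\end{remark}

%=============================================================================
\section{Examples}\label{sec:examples}

This section compares the two theorems with elementary lower bounds and checks the smallest scheme directly. All numbers are obtained from closed formulas. No computer experiments were carried out.

\subsection{Sharpness of the bounds}
Let $H_1,H_2$ be free generators. A composition of $s$ Strang steps is a product of $2s+1$ alternating exponentials, starting with $H_1$. The alternating word $H_2H_1H_2\cdots$ of length $p$ occurs in $e^{\tau H}$, but it can occur in this product only if $p\le2s$. Together with Theorem~\ref{thm:order}, this standard argument gives
\[
	\tfrac12\,p\le s(p)<\tfrac13\,(p+3)^6.
\]
Table~\ref{tab:stages} lists some stage counts. The new scheme is shorter than the triple jump for $p=40$, but it is not competitive for the orders commonly used in practice.

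\begin{table}[ht]
\caption{Number of stages for order $p$.}
\label{tab:stages}
\begin{tabular}{lccccc}
\toprule
$p$ & $8$ & $20$ & $40$ & $80$ & $160$\\
\midrule
$N$ & $2^7$ & $2^{11}$ & $2^{14}$ & $2^{17}$ & $2^{20}$\\
scheme~\eqref{eq:scheme} & $21\,845$ & $5.6\cdot10^6$ & $3.6\cdot10^8$ & $2.3\cdot10^{10}$ & $1.5\cdot10^{12}$\\
triple jump & $27$ & $19\,683$ & $1.2\cdot10^9$ & $4.1\cdot10^{18}$ & $4.9\cdot10^{37}$\\
\bottomrule
\end{tabular}
\end{table}

For the precision, we adapt an argument from~\cite{BerCCKS14}. Consider the path with vertices $0,\dots,n$, where $n\ge2$. Let $\ii H_1$ and $\ii H_2$ be the adjacency matrices of its odd and its even edges, so that $\Lambda=2$. The $(n,0)$ entry of any product of fewer than $n$ exponentials $e^{bH_i}$ vanishes. On the other hand, there is one walk of length $n$ from $0$ to $n$, and there are at most $\binom{n+2k}{k}$ walks of length $n+2k$. Hence,
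\[
	\big|(e^H)_{n,0}\big|\ge\frac1{n!}-\sum_{k\ge1}\frac{1}{k!\,(n+k)!}\ge\frac{2-e^{1/(n+1)}}{n!}\ge\frac{1}{2\,n!}.
\]
An error $\varepsilon$ therefore requires at least of the order of $\log(1/\varepsilon)/\log\log(1/\varepsilon)$ stages. Up to factors $\log\log(1/\varepsilon)$, the bound of Theorem~\ref{thm:precision} is the square of this number.

\subsection{The scheme of order four}
For $p=4$, we have $\delta=4$ and $N=32$. A symmetric scheme has order four if its coefficients add up to $1$ and their cubes add up to $0$; see~\cite[Sect.~V.3]{HaiLW06}. Writing $a_{j,k}=\gamma(\eta_j)\sin(\eta_j/2)\sin((k-\frac12)\eta_j)$ and using $4\sin^3\theta=3\sin\theta-\sin3\theta$, we find
\[
	\sum_{k}a_{j,k}=\gamma(\eta_j), \qquad \sum_ka_{j,k}^3=g(\eta_j)
\]
with
\[
	g(\eta)\coloneqq\tfrac14\,\gamma(\eta)^3\sin^2(\eta/2)\,\Big(3-\frac{1}{1+2\cos\eta}\Big).
\]
Without damping, $g$ would have a pole at $\eta=2\pi/3$. The factor $\ell=3$ in~\eqref{eq:damping} removes it, so that $g$ is a trigonometric polynomial of degree $10$. Every scalar trigonometric polynomial $w$ of degree less than $N$ satisfies $\sum_{j=1}^{2N-1}(-1)^{j+1}w(\eta_j)=w(0)$. The two sums over the entire scheme thus equal $\gamma(0)=1$ and $g(0)=0$, as required.

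%=============================================================================
\section{Conclusions}

We have shown that the number of stages of splitting and composition schemes need only grow polynomially with the order. The construction uses inner iterations whose length and damping are fixed a priori, and it extrapolates their results without leaving the class of compositions. The same principle yields product formulas whose cost is polylogarithmic in the precision. The optimal exponent of $p$, which lies between $1$ and $6$, remains unknown, and the constants would have to be reduced considerably for practical use.

%=============================================================================
%=============================================================================
\appendix
\section{Proof of a Backward Error Estimate}

It remains to provide the modified equation used in Proposition~\ref{prop:variant}. Estimates of this kind are classical; see~\cite{BenG94} and~\cite[Ch.~IX]{HaiLW06}. We give a direct proof, which recovers the generator by interpolating the iterates as in~\cite{GelV18}.

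\begin{lemma}[Modified generator]\label{lem:modified}
In the setting of Proposition~\ref{prop:variant}, there exists a matrix function $G(u,\mu)$, entire in $u$ and polynomial in $\mu$, with $G(u,0)=\tau x'(u)H$. For all $u\ge0$, this function and its propagator~\eqref{eq:propagator} satisfy
\begin{subequations}
\begin{align}
	\|G(u,\mu)\|&\le16\,\Lambda\tau\,\beta(u) &&\text{for } |\mu|\le\rho^2, \label{eq:modified:bound}\\
	\big\|W_{h^2}(u+h,u)-E(u,h)\big\|&\le4^{-N}h &&\text{for } 0<h\le\rho/2. \label{eq:modified:local}
\end{align}
\end{subequations}
\end{lemma}

\begin{proof}
Consider a formal series $\Gamma(v,h)=\sum_{n\ge1}h^{n-1}G_n(v)$ with entire coefficients, and let $V_h$ be its formal propagator. Then $V_h(v+w,v)=I+w\,\Gamma(v,h)+\calO(w^2)$ is a formal power series in $w$ and $h$. Inserting $w=\ell h$ gives
\begin{equation}\label{eq:formal}
	V_h(v+\ell h,v)=I+\sum_{n\ge1}h^n\,\ell\,q_n(\ell),
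\end{equation}
where $q_n$ is a polynomial in $\ell$ of degree less than $n$ with $q_n(0)=G_n(v)$. Its other coefficients involve only $G_1,\dots,G_{n-1}$ and their derivatives. The requirement $V_h(v+h,v)=E(v,h)$ therefore determines entire functions $G_n$ recursively and uniquely, starting with $G_1=\tau x'H$.

The symmetry of $S$ implies $E(v,-h)=E(v-h,h)^{-1}=V_h(v-h,v)$. Replacing $h$ by $-h$, we see that $\Gamma(v,-h)$ meets the same requirement as $\Gamma(v,h)$. By uniqueness, $G_n=0$ for even $n$. We define
\[
	G(v,\mu)\coloneqq\sum_{k=0}^{N-1}\mu^k\,G_{2k+1}(v),
	\qquad\text{so that}\qquad G(v,h^2)=\Gamma(v,h)+\calO(h^{2N}).
\]

To bound the coefficients, fix $u\ge0$ and set $b\coloneqq\Lambda\tau\beta(u)\le2\cdot10^{-3}$. Let $v,h$ be complex with $|v-u|\le\frac12$ and $|h|\le1/(2n)$. For $\ell\in\{1,\dots,n\}$, the series~\eqref{eq:formal} is the Taylor series of the product $E(v+(\ell-1)h,h)\cdots E(v,h)$. The moduli of its step sizes add up to at most $\frac12\tau\beta(u)$. Expanding all exponentials, we see that it differs from $I$ by at most $e^{b/2}-1\le b$. Cauchy's estimate yields $\|q_n(\ell)\|\le b\,(2n)^n$. Since the $n$th difference of $q_n$ vanishes,
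\[
	\|G_n(v)\|=\Big\|\sum_{\ell=1}^n(-1)^{\ell-1}\binom{n}{\ell}q_n(\ell)\Big\|\le b\,(4n)^n.
\]
For $n\le2N$, we have $4n\rho\le\frac12$. Hence, for $|v-u|\le\frac12$ and $|\mu|\le\rho^2$,
\[
	\|G(v,\mu)\|\le\sum_{n=1}^{2N}4nb\,(4n\rho)^{n-1}\le4b\sum_{n\ge1}n\,2^{1-n}=16\,b,
\]
which includes~\eqref{eq:modified:bound}.

Finally, consider $D(h)\coloneqq W_{h^2}(u+h,u)-E(u,h)$. This is an entire function of $h$ with $D(h)=\calO(h^{2N+1})$. For $|h|=\rho$, we have
\[
	\|D(h)\|\le\big(e^{16b\rho}-1\big)+\big(e^{b\rho}-1\big)\le34\,b\,\rho\le\rho.
\]
The Schwarz lemma gives $\|D(h)\|\le|h|\,(|h|/\rho)^{2N}$ for $|h|\le\rho$, and~\eqref{eq:modified:local} follows.
\end{proof}

\end{document}
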